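\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{pclaim}[theorem]{Claim}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\dg}[1]{\langle #1\rangle}
\newcommand{\fsp}[2]{\mathcal{F}_{#1}(#2)}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}

\title[Edmonds' Problem for Generators of Bounded Rank]{Edmonds' Problem in Polynomial Time for Generators of Bounded Rank}
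\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
{\em Edmonds' problem} asks for the rank of a matrix whose entries are affine functions of variables.
Bipartite matching is an instance with coefficient matrices of rank one, and nonbipartite matching is an instance with coefficient matrices of rank two.
For graphs with perfect matchings, the {\em Dulmage-Mendelsohn decomposition} and its nonbipartite generalization describe which entries of the inverse matrix vanish.
We prove that tractability does not end at rank two.
For every fixed $\rho$, Edmonds' problem over the rationals or a finite field can be solved in deterministic polynomial time whenever the span of the coefficient matrices is generated by matrices of rank at most $\rho$.
The generators need not be given.
Furthermore, all polynomial relations of any fixed degree among the entries of the inverse can be computed in deterministic polynomial time.
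Both results come from a local characterization of these relations, which we derive from Ramsey's theorem and a chain condition for prime ideals.
\end{abstract}

\maketitle

\section{Introduction}

We solve Edmonds' problem in deterministic polynomial time for matrix spaces generated by matrices of bounded rank.
{\em Edmonds' problem}~\cite{edmonds} is to compute the rank of a {\em symbolic matrix}
$A(x)=A_0+x_1A_1+\cdots+x_mA_m$
over the field of rational functions in $x_1,\ldots,x_m$.
It is the common algebraic form of matching, linear matroid intersection, and linear matroid parity~\cite{lovasz89}.
A random substitution solves it with high probability~\cite{lovasz79}, whereas a deterministic polynomial time algorithm for all instances would imply new circuit lower bounds~\cite{ki}.

The classical tractable instances have coefficient matrices of very small rank.
If $A_1,\ldots,A_m$ have rank one, then the problem amounts to linear matroid intersection~\cite{lovasz89,geelen99,iks}.
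Ivanyos, Karpinski, Qiao, and Santha~\cite{ikqs}, answering a question of Gurvits~\cite{gurvits}, extended this case to spaces whose generators of rank one are not given.
Skew-symmetric coefficients of rank two lead to linear matroid parity~\cite{lovasz89,gi}.
Another tractable family of rank two consists of the generic partitioned matrices with $2\times 2$ blocks~\cite{im,hi}.
Each of these cases has its own min-max theorem, and the dual optimizers are described by canonical decompositions.
The prototype is the {\em Dulmage-Mendelsohn \textup{(}DM\textup{)} decomposition} of a bipartite graph~\cite{dm}.
It was extended to partitioned matrices by Ito, Iwata, and Murota~\cite{iim,im}, and to arbitrary graphs by Kita~\cite{kita}, who suggested that the nonbipartite structure may point to a wider theory of matroidal optimization.

We know of no such min-max theorem for coefficients of arbitrary bounded rank, and the published general methods do not yield the rank in polynomial time.
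The {\em noncommutative rank} is computable in polynomial time~\cite{ggow,iqs}, and Iwamasa~\cite{iwamasa} recently studied it for spaces generated in bounded rank.
However, it differs from the rank already for the Tutte matrix of a triangle.
The rank itself admits a deterministic approximation scheme~\cite{bjp}.
Recently announced lower bounds for the permanent give identity tests over the integers in subexponential time; see Goel~\cite{goel}.

In this paper, we show that a bound on the rank of the generators suffices by itself.
Fix $\rho$, and assume that the span of $A_1,\ldots,A_m$ over the algebraic closure is generated by matrices of rank at most $\rho$.
The matrix $A_0$ is arbitrary, and the generators are not part of the input.
We prove that, over the rationals or a finite field, the rank of $A(x)$ and a substitution attaining it can be computed in deterministic polynomial time (Theorem~\ref{thm:edmonds}).
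This covers matrices in which each variable occurs a bounded number of times, generic partitioned matrices with blocks of bounded size, and rigidity matrices of graphs of bounded degree.

We also determine the structure of the inverse matrix.
A {\em relation} is a polynomial that vanishes on the entries of $A(x)^{-1}$.
For the Tutte matrix, the relations stating that a single entry is zero encode the forbidden pairs of the nonbipartite DM decomposition.
We prove that, for fixed $\rho$ and $d$, all relations of degree at most $d$ can be computed in deterministic polynomial time (Theorem~\ref{thm:relations}).

The algorithm is a local search, and its correctness is the substance of the paper.
The obstacle is a polynomial that vanishes at the current inverse and becomes nonzero only if many variables are changed together.
For example, the corner entry of the inverse of a bidiagonal matrix with unit diagonal is, up to sign, the product of all the off-diagonal entries.
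We show that such a polynomial forces a second one, which requires fewer changes but may be much more complex.
Repeating this step gives no evident bound on the complexity.
However, if the complexity grew without bound, then Ramsey's theorem would produce an infinite ascending chain of invariant prime ideals, and we prove that no such chain exists.

Several ingredients have earlier sources.
Improving a substitution locally is the method of Geelen~\cite{geelen99,geelen00}, and changing boundedly many variables at a time is the method of Bl\"aser, Jindal, and Pandey~\cite{bjp}.
The principle that a generic shift creates a monomial of small support is due to Shpilka and Volkovich~\cite{sv} and Agrawal, Saha, and Saxena~\cite{ass}.
We implement it with a lower bound of Forbes, Shpilka, Tzameret, and Wigderson~\cite{fstw}.
Our chain condition is modeled on the well-ordering of dimension polynomials in differential algebra~\cite{sit}; see also \cite{ns} for related finiteness results over fields with a symmetric group action.

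The exponent of our running time is a computable function of $\rho$, but the proof gives no practical bound on it.
We do not obtain a min-max formula, and we do not treat the weighted problem.

Section~\ref{sec:notation} fixes the notation, and Section~\ref{sec:pre} collects known results.
Section~\ref{sec:prime} introduces coherent primes and proves the chain condition.
Section~\ref{sec:degenerate} studies degenerate arrays.
Section~\ref{sec:main} proves the local characterization of relations.
Section~\ref{sec:dm} explains the connection with the DM decomposition of graphs.
Section~\ref{sec:alg} gives the algorithms and their consequences.

\section{Notation} \label{sec:notation}

\subsection{General Definitions}
We write $\N=\{0,1,2,\ldots\}$ and $[q]=\{1,\ldots,q\}$.
The algebraic closure of a field $\F$ is denoted by $\Fbar$.
The submatrix of $A$ with rows $I$ and columns $J$ is denoted by $A[I,J]$.
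Unless otherwise stated, degree means total degree.
A positive integer $\rho$ is fixed throughout, and all constants may depend on it.
They never depend on the field.

\subsection{Symbolic Matrices}
Let $A(x)=A_0+\sum_{i=1}^m x_iA_i$, where $A_0,\ldots,A_m$ are matrices of the same size over $\F$.
Its rank is taken over $\F(x)$.
We say that $A$ is {\em $\rho$-generated} if the $\Fbar$-linear span of $A_1,\ldots,A_m$ is spanned by its members of rank at most $\rho$.
This property is preserved by taking a submatrix and by appending constant rows or columns.

\subsection{Relations}
Assume that $A$ is a nonsingular $n\times n$ symbolic matrix.
Let $Y$ be an $n\times n$ matrix of indeterminates, and let $\F[Y]$ be the polynomial ring in its entries.
A polynomial $f\in\F[Y]$ is a {\em relation} of $A$ if $f(A(x)^{-1})=0$ holds in $\F(x)$.
A point $p\in\F^m$ is {\em regular} if $A(p)$ is nonsingular.

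\subsection{Arrays and Tests}
Let $E$ be a finite linearly ordered set.
An {\em array} on $E$ is a square matrix over a field whose rows and columns are indexed by $E\times[\rho]$.
For an array $B$ and $Q\subseteq E$, the principal submatrix on $Q\times[\rho]$ is denoted by $B[Q]$.
We regard it as an array on $[|Q|]$ through the order of $Q$.
For a vector $z=(z_e)_{e\in E}$, we denote by $\dg{z}$ the diagonal array with entry $z_e$ at each index $(e,a)$.

For $q\ge 1$, let
\[
R_q:=\Z[\,y_{ij}^{ab} : i,j\in[q],\ a,b\in[\rho]\,].
\]
A {\em test of size $q$} is an element of $R_q$, with $q$ regarded as part of the data.
It is evaluated at an array on $[q]$ by substituting the entry in row $(i,a)$ and column $(j,b)$ for $y_{ij}^{ab}$.
The {\em complexity} of a test is the maximum of its size, its degree, and the absolute values of its coefficients.
There are only finitely many tests of complexity at most a given number.

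\section{Preliminaries} \label{sec:pre}

\subsection{Ramsey's Theorem and Upper Ideals}

We use both the finite and the infinite form of Ramsey's theorem.

\begin{theorem}[Ramsey~\cite{ramsey}] \label{thm:ramsey}
Let $k$ and $c$ be positive integers.
If $H$ is a sufficiently large finite set whose subsets of size at most $k$ are colored with $c$ colors, then $H$ has a $k$-element subset within which the color of a subset depends only on its size.
If the pairs from an infinite set are colored with $c$ colors, then some infinite subset has all its pairs of the same color.
\end{theorem}

We order $\N^k$ coordinatewise.
Its upper ideals correspond to the monomial ideals in $k$ variables, and hence they have no infinite strictly ascending chain.

\begin{theorem}[Maclagan~\cite{maclagan}] \label{thm:maclagan}
Every infinite family of upper ideals of $\N^k$ has two distinct members one of which contains the other.
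\end{theorem}

\begin{corollary} \label{cor:descending}
Every infinite sequence $U_1,U_2,\ldots$ of upper ideals of $\N^k$ has an infinite subsequence in which each member contains all later ones.
\end{corollary}

\begin{proof}
Color a pair $i<j$ according to whether $U_i\supseteq U_j$, $U_i\subsetneq U_j$, or neither holds.
The last two colors admit no infinite monochromatic set, so Theorem~\ref{thm:ramsey} gives the claim.
\end{proof}

\subsection{Updates of Low Rank}

The next identities are the Woodbury formula and its direct consequence.

\begin{fact} \label{fact:woodbury}
Let $M$ and $M+UZV^{\top}$ be nonsingular, and let $B:=V^{\top}M^{-1}U$.
Then,
\begin{align*}
(M+UZV^{\top})^{-1}&=M^{-1}-M^{-1}U\,Z(I+BZ)^{-1}\,V^{\top}M^{-1},\\
V^{\top}(M+UZV^{\top})^{-1}U&=(I+BZ)^{-1}B.
\end{align*}
\end{fact}

\subsection{Polynomials Vanishing on Diagonals}

Let $K$ be a field, $u=(u_1,\ldots,u_q)$, and $w=(w_1,\ldots,w_q)$.
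For $h\in K[u,w]$, let $\rk h$ be the least number of terms in an expression $h=\sum_k a_k(u)b_k(w)$.
This is the rank of the coefficient matrix of $h$, whose rows and columns are indexed by the monomials in $u$ and in $w$, respectively.
The next lemma is essentially due to Forbes, Shpilka, Tzameret, and Wigderson~\cite{fstw}.
We include a proof valid in every characteristic.

\begin{lemma} \label{lem:multiple}
If $h\in K[u,w]$ is nonzero and is divisible by $w_i-u_i$ for each $i\in[q]$, then $\rk h\ge 2^q$.
\end{lemma}

\begin{proof}
We use induction on $q$, for all fields at once.
The case $q=0$ is trivial.
Write $h=(w_q-u_q)^{\alpha}h_1$ with $\alpha\ge1$ maximum.
Let $t$ be a new indeterminate, and let $h_0$ be obtained from $h_1$ by setting $u_q=w_q=t$.
Then, $h_0$ is a nonzero polynomial over $K(t)$ that is divisible by $w_i-u_i$ for each $i<q$.
Hence, its coefficient matrix $H_0$ has rank at least $2^{q-1}$.

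Substitute $u_q=t+\xi$ and $w_q=t+\eta$ in $h$, and regard $\xi$ and $\eta$ as a row variable and a column variable over $K(t)$.
This does not increase $\rk h$.
The result is $(\eta-\xi)^{\alpha}(h_0+h_2)$, where $h_2$ lies in the ideal $(\xi,\eta)$.
Its coefficients at $1$, $\eta^{\alpha}$, and $\xi^{\alpha}$ are $0$, $h_0$, and $\pm h_0$, respectively.
Thus, its coefficient matrix has a submatrix of the form
\[
\begin{pmatrix} 0 & H_0\\ \pm H_0 & * \end{pmatrix},
\]
whose rank is at least $2\rank H_0\ge 2^q$.
\end{proof}

\section{Coherent Primes} \label{sec:prime}

We now define the objects that record the equations of an array all of whose principal subarrays of a given size behave alike.
A strictly increasing map $\pi:[q]\to[r]$ induces a ring homomorphism $\pi_*:R_q\to R_r$ that sends $y_{ij}^{ab}$ to $y_{\pi(i)\pi(j)}^{ab}$.

\begin{definition}
A {\em coherent prime} is a sequence $\pp=(\pp_q)_{q\ge1}$ of prime ideals $\pp_q\subseteq R_q$ such that $\pi_*^{-1}(\pp_r)=\pp_q$ for every strictly increasing map $\pi:[q]\to[r]$.
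Its {\em characteristic} is the common characteristic of the rings $R_q/\pp_q$.
We write $\pp\subseteq\pp'$ if $\pp_q\subseteq\pp'_q$ for every $q$.
\end{definition}

With doubly indexed variables, invariant ideals in general violate the ascending chain condition; see Hillar and Sullivant~\cite{hs}.
The next theorem shows that prime ideals satisfy it.

\begin{theorem} \label{thm:acc}
There is no infinite chain $\pp^1\subsetneq\pp^2\subsetneq\cdots$ of coherent primes of the same characteristic.
\end{theorem}

\begin{proof}
Order the variables $y_{ij}^{ab}$ of each $R_q$ lexicographically by $(i,j,a,b)$.
Every $\pi_*$ preserves this order.
Let $\pp$ be a coherent prime.
Call a variable of $R_q$ {\em dependent} for $\pp$ if, in the fraction field of $R_q/\pp_q$, it is algebraic over the subfield generated by the preceding variables.
The other variables form a transcendence basis over the prime field.
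Denote their number by $\delta_q(\pp)$.
By coherence, $\pi_*$ induces an embedding of fraction fields.
Therefore, it sends dependent variables to dependent variables.

The {\em shape} of the variable $y_{ij}^{ab}$ of $R_q$ consists of $a$, $b$, and the sign of $i-j$.
There are $3\rho^2$ shapes.
Its {\em gap vector} is
\[
\bigl(\min\{i,j\}-1,\ |i-j|-1,\ q-\max\{i,j\}\bigr)\in\N^3
\]
if $i\ne j$, and is $(i-1,q-i)\in\N^2$ if $i=j$.
The shape and the gap vector determine both $q$ and the variable.
If two variables have the same shape and the gap vector of the first is at most that of the second, then some $\pi_*$ sends the first to the second.
Hence, for each shape, the gap vectors of the dependent variables form an upper ideal.

Suppose that an infinite chain exists.
Apply Corollary~\ref{cor:descending} to each shape in turn.
We obtain $k<l$ such that every variable dependent for $\pp^l$ is dependent for $\pp^k$.
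Thus, $\delta_q(\pp^l)\ge\delta_q(\pp^k)$ for every $q$.
On the other hand, $\pp^k_q\subsetneq\pp^l_q$ holds for some $q$.
As the characteristics agree, these ideals correspond to strictly nested prime ideals of a polynomial ring over the prime field.
The dimensions of the quotients are $\delta_q(\pp^k)$ and $\delta_q(\pp^l)$, so that $\delta_q(\pp^l)<\delta_q(\pp^k)$.
This is a contradiction.
\end{proof}

Theorems~\ref{thm:ramsey} and \ref{thm:acc} give the following finite statement, which is the form we use later.

\begin{lemma} \label{lem:finite}
Let $(r_j)_{j\ge1}$ and $(c_j)_{j\ge1}$ be sequences of positive integers with $r_j\le c_j$.
Then, there is a positive integer $N$ with the following property.
There are no arrays $B_1,\ldots,B_N$ on $[N]$ over a common field such that, for every $j<N$,
\begin{enumerate}
\item[(i)] for every $Q\subseteq[N]$, each test of size $|Q|$ and complexity at most $N$ that vanishes at $B_j[Q]$ also vanishes at $B_{j+1}[Q]$; and,
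\item[(ii)] for every $Q\subseteq[N]$ with $|Q|=r_j$, some test of size $r_j$ and complexity at most $c_j$ vanishes at $B_{j+1}[Q]$ but not at $B_j[Q]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that such arrays exist for every $N$.
For each $k\ge1$, take such arrays with $N\ge k$ sufficiently large.
Color each $Q\subseteq[N]$ with $|Q|\le k$ by the set of pairs $(j,g)$ such that $j\le k$, the test $g$ has size $|Q|$ and complexity at most $k$, and $g(B_j[Q])=0$.
The number of colors is bounded in terms of $k$.
Hence, Theorem~\ref{thm:ramsey} gives a $k$-element set $H_k$ within which the color depends only on the size.
For $j\le k$ and a test $g$ of complexity at most $k$, let $\chi_k(j,g):=0$ if $g(B_j[Q])=0$ for the sets $Q\subseteq H_k$ of the size of $g$, and let $\chi_k(j,g):=1$ otherwise.

There are countably many pairs $(j,g)$.
By diagonalization, we can pass to a subsequence of the indices $k$ along which every $\chi_k(j,g)$ is eventually constant.
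Let $\pp^j_q$ be the set of $g\in R_q$ for which the eventual value is $0$.

Each instance of the axioms of a prime ideal involves finitely many tests.
For large $k$, their membership in $\pp^j_q$ agrees with their vanishing at a single array over a field.
Hence, $\pp^j_q$ is a prime ideal.
Evaluating $\pi_*g$ on a subset of $H_k$ amounts to evaluating $g$ on a subset of that set, so $\pp^j$ is coherent.
For each $k$, the arrays are over a common field, so all $\pp^j$ have the same characteristic.
From (i), we have $\pp^j\subseteq\pp^{j+1}$.

Finally, fix $j$.
Choose $k\ge\max\{j+1,c_j\}$ in the subsequence so large that $\chi_k(j,g)$ and $\chi_k(j+1,g)$ have their eventual values for all tests $g$ of complexity at most $c_j$.
Then, (ii) applied to a subset of $H_k$ shows $\pp^j\ne\pp^{j+1}$.
This contradicts Theorem~\ref{thm:acc}.
\end{proof}

\section{Degenerate Arrays} \label{sec:degenerate}

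For a positive integer $d$, let $q(d)$ be the least positive integer $q$ with
\begin{equation} \label{eq:q}
2^q>(\rho^2q^2+1)^d .
\end{equation}
In this section, let $q:=q(d)$, let $B$ be an array on $[q]$ over a field $K$, and let $z=(z_1,\ldots,z_q)$ be indeterminates.
Define
\[
\Gamma_B(z):=\dg{z}\,(I+B\dg{z})^{-1}.
\]
The polynomial $\det(I+B\dg{z})$ has constant term $1$, so any $z_i$ can be set to zero in $\Gamma_B(z)$.

\begin{definition}
Let $\fsp{d}{B}$ be the $K$-linear span of the products of at most $d$ entries of $\Gamma_B(z)$, including the empty product.
We say that $B$ is {\em $d$-degenerate} if $\fsp{d}{B}$ has a nonzero member that vanishes on each of the hyperplanes $z_1=0,\ldots,z_q=0$.
\end{definition}

The dimension of $\fsp{d}{B}$ is at most $(\rho^2q^2+1)^d$.
Lemma~\ref{lem:test} shows that degeneracy is detected by finitely many tests, and Lemma~\ref{lem:shift} shows that a generic shift removes it.

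\begin{lemma} \label{lem:test}
There is an integer $\sigma(d)\ge\max\{d,q(d)\}$ such that whether $B$ is $d$-degenerate depends only on which tests of size $q$ and complexity at most $\sigma(d)$ vanish at $B$.
\end{lemma}

\begin{proof}
Multiply each product of at most $d$ entries of $\Gamma_B(z)$ by $\det(I+B\dg{z})^d$.
By Cramer's rule, the result is a polynomial in $z$ whose coefficients are the values at $B$ of elements of $R_q$ independent of $B$ and $K$.
Arrange these elements in a matrix $C$ over $R_q$, with one column for each product and one row for each occurring monomial in $z$.
Let $C'$ consist of the rows of the monomials not divisible by $z_1\cdots z_q$.
Then, $B$ is $d$-degenerate if and only if some vector is annihilated by $C'(B)$ but not by $C(B)$.
This is equivalent to $\rank C'(B)<\rank C(B)$.
It therefore suffices to take $\sigma(d)$ at least as large as the complexity of every minor of $C$.
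\end{proof}

\begin{lemma} \label{lem:shift}
Let $u=(u_1,\ldots,u_q)$ be new indeterminates.
Then, the array $B':=(I+B\dg{u})^{-1}B$ over $K(u)$ is not $d$-degenerate.
\end{lemma}

\begin{proof}
We have $\Gamma_B(u)=(I+\dg{u}B)^{-1}\dg{u}$ and $I+B\dg{u+z}=(I+B\dg{u})(I+B'\dg{z})$.
Therefore,
\begin{align*}
\Gamma_B(u+z)-\Gamma_B(u)
&=(I+\dg{u}B)^{-1}\,\dg{z}\,(I+B\dg{u+z})^{-1}\\
&=(I+\dg{u}B)^{-1}\,\Gamma_{B'}(z)\,(I+B\dg{u})^{-1}.
\end{align*}
Put $w:=u+z$.
It follows that each entry of $\Gamma_{B'}(z)$ is a $K(u)$-linear combination of $1$ and the entries of $\Gamma_B(w)$.
Hence, every member of $\fsp{d}{B'}$ has the form $\sum_k c_k(u)f_k(w)$, where $c_k\in K(u)$ and the $f_k$ form a basis of $\fsp{d}{B}$.

Suppose that such a member is nonzero and vanishes on every hyperplane $z_i=0$.
Multiply it by $\det(I+B\dg{w})^d$ and by a common denominator of the $c_k$.
We obtain a nonzero polynomial $h\in K[u,w]$ that is divisible by every $w_i-u_i$ and satisfies $\rk h\le(\rho^2q^2+1)^d$.
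By \eqref{eq:q}, this contradicts Lemma~\ref{lem:multiple}.
\end{proof}

\section{Local Characterization of Relations} \label{sec:main}

We now prove our main structural results.
We first work with the generators of low rank explicitly, and then remove them from the statement.

\subsection{Saturated Matrices} \label{sec:main:saturated}

Let $K$ be a field, let $M$ be a nonsingular $n\times n$ matrix over $K$, and let $E$ be a finite linearly ordered set.
For each $e\in E$, let $U_e$ and $V_e$ be $n\times\rho$ matrices over $K$, and let $u_e$ be an indeterminate.
Let $U$ and $V$ be the concatenations of the $U_e$ and of the $V_e$, respectively.
For $X\subseteq E$, define
\[
M_X:=M+\sum_{e\in X}u_eU_eV_e^{\top},
\qquad
B_X:=V^{\top}M_X^{-1}U .
\]
The determinant of $M_X$ has nonzero constant term.
Thus, $B_X$ is an array on $E$ over $K(u)$, and any $u_e$ can be set to zero in $M_X^{-1}$.

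\begin{definition}
A polynomial $f\in K[Y]$ {\em survives} on $X$ if $f(M_X^{-1})\ne0$; otherwise, it {\em vanishes} on $X$.
A {\em support} of $f$ is an inclusion-wise minimal set on which $f$ survives.
\end{definition}

If $f$ survives on $X$, then it survives on every superset of $X$.
A {\em placed test} is a test $g$ together with a set $Q\subseteq E$ of the same size.
We identify it with the polynomial $g((V^{\top}YU)[Q])\in K[Y]$, whose degree is at most that of $g$.
It survives on $X$ if and only if $g(B_X[Q])\ne0$.

\begin{definition}
We say that $M$ is {\em $s$-saturated} if every placed test of complexity at most $s$ that vanishes on $\emptyset$ vanishes on every $X\subseteq E$ with $|X|\le s$.
\end{definition}

An $s$-saturated matrix is also $s'$-saturated for every $s'\le s$.
The next lemma turns a polynomial with a large support into a placed test with a smaller support.
It is essential that the test can be placed on any subset of the appropriate size.

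\begin{lemma} \label{lem:transfer}
Let $M$ be $\sigma(d)$-saturated, and let $X$ be a support of a polynomial $f\in K[Y]$ of degree at most $d$.
Then, for every $Q\subseteq X$ with $|Q|=q(d)$, some test of complexity at most $\sigma(d)$ placed on $Q$ vanishes on $\emptyset$ and survives on $X\setminus Q$.
\end{lemma}

\begin{proof}
Let $B:=B_{X\setminus Q}[Q]$, regarded as an array over $K':=K(u_e: e\in X\setminus Q)$, and let $z:=(u_e)_{e\in Q}$.
By the first identity of Fact~\ref{fact:woodbury}, each entry of $M_X^{-1}$ is a $K'$-linear combination of $1$ and the entries of $\Gamma_B(z)$.
Hence, $f(M_X^{-1})$ is a nonzero member of $\fsp{d}{B}$.
Setting $u_e=0$ for $e\in Q$ turns it into $f(M_{X\setminus\{e\}}^{-1})$, which is zero by the minimality of $X$.
Thus, $B_{X\setminus Q}[Q]$ is $d$-degenerate.

By the second identity of Fact~\ref{fact:woodbury} and Lemma~\ref{lem:shift}, the array $B_Q[Q]$ is not $d$-degenerate.
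Since $|Q|\le\sigma(d)$, saturation implies that the same tests of complexity at most $\sigma(d)$ vanish at $B_Q[Q]$ and at $B_\emptyset[Q]$.
By Lemma~\ref{lem:test}, $B_\emptyset[Q]$ is not $d$-degenerate either.

Applying Lemma~\ref{lem:test} again, we find a test of complexity at most $\sigma(d)$ that vanishes at exactly one of $B_\emptyset[Q]$ and $B_{X\setminus Q}[Q]$.
As survival passes to supersets, it vanishes at the former.
\end{proof}

Lemmas~\ref{lem:finite} and \ref{lem:transfer} together bound the size of every support.

\begin{theorem} \label{thm:support}
For every $d\ge1$, there is an integer $s(d)\ge\max\{d,q(d)\}$, depending only on $\rho$ and $d$, with the following property.
If $M$ is $s(d)$-saturated, then every support of a polynomial in $K[Y]$ of degree at most $d$ has fewer than $q(d)$ elements.
\end{theorem}

\begin{proof}
Let $d_0:=d$, and let $d_{j+1}:=\sigma(d_j)$ and $q_j:=q(d_j)$ for $j\ge0$.
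The sequence $(d_j)$ is nondecreasing, and $q_j\le d_{j+1}$.
Let $N$ be given by Lemma~\ref{lem:finite} for $r_j:=q_{2j-1}$ and $c_j:=d_{2j}$.
Define $s(d):=\max\{N,d_{2N}\}$.

Suppose that $M$ is $s(d)$-saturated and that a polynomial of degree at most $d_0$ has a support $X_0$ with $|X_0|\ge q_0$.
For $j\ge1$, call a set $X\subseteq E$ {\em $j$-active} if some placed test of complexity at most $d_j$ vanishes on $\emptyset$ and survives on $X$.

\begin{pclaim} \label{claim:chain}
There are sets $X_0\supsetneq X_1\supsetneq\cdots\supsetneq X_{2N-1}$ such that, for each $j\ge1$, the set $X_j$ is a minimal $j$-active set, is a support of a polynomial of degree at most $d_j$, and has more than $s(d)$ elements.
\end{pclaim}

\begin{proof}
Let $1\le j\le 2N-1$.
Assume that $X_{j-1}$ is a support of a polynomial of degree at most $d_{j-1}$ and that $|X_{j-1}|\ge q_{j-1}$.
Take any $Q\subseteq X_{j-1}$ of size $q_{j-1}$.
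By Lemma~\ref{lem:transfer}, the set $X_{j-1}\setminus Q$ is $j$-active.
Let $X_j$ be a minimal $j$-active subset of it.
Then, $X_j$ is a support of any placed test that makes it $j$-active.
Since $d_j\le s(d)$, saturation gives $|X_j|>s(d)\ge d_{j+1}\ge q_j$.
Hence, the construction continues.
\end{proof}

Let $1\le j\le 2N-3$, and let $Q$ be any subset of $X_j$ of size $q_j$.
By Lemma~\ref{lem:transfer}, some test of complexity at most $d_{j+1}$ placed on $Q$ vanishes on $\emptyset$ and survives on $X_j\setminus Q$.
It then survives on $X_j$.
On the other hand, $X_{j+2}$ is a proper subset of the minimal $(j+1)$-active set $X_{j+1}$, and so it is not $(j+1)$-active.
Therefore, this test vanishes at $B_{X_{j+2}}[Q]$ but not at $B_{X_j}[Q]$.

Now take $H\subseteq X_{2N-1}$ with $|H|=N$, and consider the $N$ arrays
\[
B_{X_1}[H],\ B_{X_3}[H],\ \ldots,\ B_{X_{2N-1}}[H]
\]
over $K(u)$.
They satisfy condition (i) of Lemma~\ref{lem:finite}, because each is obtained from the preceding one by setting variables to zero.
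They satisfy condition (ii) by the previous paragraph.
This contradicts the choice of $N$.
\end{proof}

\subsection{Stable Curves}

In the rest of this section, let $A$ be a nonsingular $\rho$-generated $n\times n$ symbolic matrix in $m$ variables over a field $\F$.
A {\em curve} is a vector $\gamma\in\F[t]^m$ with $\det A(\gamma)\ne0$.
For $f\in\F[Y]$ and new indeterminates $z=(z_1,\ldots,z_m)$, we regard
\[
f_\gamma(z):=f\bigl(A(\gamma+z)^{-1}\bigr)
\]
as a power series in $z$ over $\F(t)$.

\begin{definition}
A curve $\gamma$ is {\em $L$-stable} if, for every $f\in\F[Y]$ of degree at most $L$ with $f(A(\gamma)^{-1})=0$, the series $f_\gamma(z)$ has no term of degree at most $L$.
\end{definition}

This condition does not refer to the generators.
Define $L(d):=\rho\, s(d)^2$.
Theorem~\ref{thm:support} now yields the local characterization.

\begin{theorem} \label{thm:stable}
Let $\gamma$ be an $L(d)$-stable curve.
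Then, a polynomial $f\in\F[Y]$ of degree at most $d$ is a relation of $A$ if and only if $f(A(\gamma)^{-1})=0$.
\end{theorem}

\begin{proof}
A relation clearly vanishes at $A(\gamma)^{-1}$.
For the converse, write $s:=s(d)$ and $L:=L(d)$.

First, the stability condition also holds for polynomials over $\Fbar$.
Indeed, write such a polynomial as $\sum_k\omega_kg_k$, where $g_k\in\F[Y]$ and the $\omega_k\in\Fbar$ are linearly independent over $\F$.
The $\omega_k$ remain linearly independent over $\F(t)$.
Hence, the sum vanishes at $A(\gamma)^{-1}$ only if every $g_k$ does.

Choose $n\times\rho$ matrices $U_e,V_e$ over $\Fbar$, indexed by a finite ordered set $E$, such that the matrices $U_eV_e^{\top}$ and the matrices $A_1,\ldots,A_m$ have the same span over $\Fbar$.
We use the notation of Section~\ref{sec:main:saturated} with $K:=\Fbar(t)$ and $M:=A(\gamma)$.

\begin{pclaim} \label{claim:local}
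If $g\in\Fbar[Y]$ has degree at most $s$ and vanishes on $\emptyset$, then it vanishes on every $X\subseteq E$ with $|X|\le s$.
\end{pclaim}

\begin{proof}
The series $g(M_X^{-1})$ is obtained from $g_\gamma(z)$ by substituting linear forms in $(u_e)_{e\in X}$ for $z$.
By stability, it has no term of degree at most $L$.
The same is then true of $h:=(\det M_X)^s\,g(M_X^{-1})$.
By Cramer's rule, $h$ is a linear combination of products of $s$ minors of $M_X$.
Each minor has degree at most $\rho$ in each $u_e$, since the coefficient matrix of $u_e$ has rank at most $\rho$.
Thus, $h$ is a polynomial of degree at most $\rho s|X|\le L$, and so $h=0$.
\end{proof}

Placed tests have coefficients in $\Fbar$, so Claim~\ref{claim:local} shows that $M$ is $s$-saturated.
Let $f\in\F[Y]$ have degree at most $d$ and vanish at $M^{-1}$.
By Theorem~\ref{thm:support}, any support of $f$ has fewer than $q(d)\le s$ elements.
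By Claim~\ref{claim:local}, no such support exists.
Hence, $f(M_E^{-1})=0$.
As every $A_i$ with $i\ge1$ lies in the span of the matrices $U_eV_e^{\top}$, a substitution of linear forms in $z$ for the $u_e$ gives $f(A(\gamma+z)^{-1})=0$.
The change of variables $x=\gamma+z$ shows that $f$ is a relation.
\end{proof}

\subsection{Closed Samples}

We next express Theorem~\ref{thm:stable} in terms of finitely many points.
Fix $d$, and let
\[
L:=L(d),\qquad b:=\binom{n^2+L}{L},\qquad \kappa:=n(L+1)b+1 .
\]
Assume that $\F$ contains a set $\Sigma=\{a_1,\ldots,a_\kappa\}$ of $\kappa$ elements, where $a_1=0$.
For a regular point $p$, let $\nu(p)\in\F^b$ be the vector of the values at $A(p)^{-1}$ of all monomials in $Y$ of degree at most $L$.

\begin{definition}
A {\em sample} is a nonempty sequence $P=(p_1,\ldots,p_r)$ of regular points such that $\nu(p_1),\ldots,\nu(p_r)$ are linearly independent; thus $r\le b$.
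Let $\gamma_P$ be the curve of degree less than $r$ with $\gamma_P(a_k)=p_k$ for each $k\in[r]$.
A {\em neighbor} of $P$ is a point $\gamma_P(a)+z$, where $a\in\Sigma$ and $z\in\Sigma^m$ has at most $L$ nonzero coordinates.
We say that $P$ is {\em closed} if $\nu(p)$ lies in the span of $\nu(p_1),\ldots,\nu(p_r)$ for every regular neighbor $p$.
\end{definition}

\begin{theorem} \label{thm:closed}
Let $P=(p_1,\ldots,p_r)$ be a closed sample.
Then, a polynomial $f\in\F[Y]$ of degree at most $d$ is a relation of $A$ if and only if $f(A(p_k)^{-1})=0$ for every $k\in[r]$.
\end{theorem}

\begin{proof}
Write $\gamma:=\gamma_P$.
Let $g\in\F[Y]$ have degree at most $L$ and vanish at every $A(p_k)^{-1}$.
We first show that $g_\gamma(z)$ has no term of degree at most $L$.

Take $I\subseteq[m]$ with $|I|\le L$, set $z_i=0$ for $i\notin I$, and consider
\[
h(t,z):=\bigl(\det A(\gamma+z)\bigr)^{L+1}\,g\bigl(A(\gamma+z)^{-1}\bigr).
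\]
This is a polynomial divisible by $\det A(\gamma+z)$.
It is a linear combination of products of $L+1$ minors, and so its degree in each variable is at most $n(L+1)b<\kappa$.
Every element of $\Sigma\times\Sigma^I$ defines a neighbor of $P$.
If this neighbor is regular, then $h$ vanishes there because $P$ is closed.
Otherwise, $h$ vanishes there because the determinant does.
Hence, $h=0$.
Every monomial of degree at most $L$ involves at most $L$ variables, so the assertion on $g_\gamma$ follows.
In particular, its constant term $g(A(\gamma)^{-1})$ is zero.

A polynomial that vanishes at $A(\gamma)^{-1}$ vanishes at every $A(p_k)^{-1}$.
Therefore, $\gamma$ is $L$-stable, and the two vanishing conditions are equivalent in degree at most $L$.
As $d\le L$, Theorem~\ref{thm:stable} completes the proof.
\end{proof}

\section{DM Decomposition of Graphs as a Set of Relations} \label{sec:dm}

This section locates the nonbipartite DM decomposition among the relations studied above.
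It is not needed for the algorithms.
Let $G$ be a graph on $[n]$ with a perfect matching $F$.
Its {\em Tutte matrix} $T$ has entries $T_{uv}=x_{uv}$ and $T_{vu}=-x_{uv}$ for each edge $uv$ with $u<v$, and is zero elsewhere.
This matrix is nonsingular and $2$-generated.

Kita~\cite{kita} assigns a DM component $K(S)$ to each class $S$ of the general Kotzig-Lov\'asz partition of the vertices.
The components carry a partial order and a symmetric {\em forbidden relation} $\smile$.
For $u\in S$ and $v\in S'$, the results of \cite[Section~5]{kita} show that $K(S)\smile K(S')$ holds exactly when $u$ and $v$ are joined by an $F$-alternating path whose end edges are in $F$.
For distinct $u$ and $v$, such a path exists exactly when $G-u-v$ has a perfect matching.
This is in turn equivalent to $(T^{-1})_{uv}\ne0$; see Rabin and Vazirani~\cite{rv}.
The diagonal of $T^{-1}$ is zero.
We thus have the following.

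\begin{observation} \label{obs:dm}
Let $u\in S$ and $v\in S'$.
The variable $Y_{uv}$ is a relation of $T$ if and only if the pair of $K(S)$ and $K(S')$ is not forbidden.
\end{observation}

In the DM decomposition, the forbidden pairs are obtained from local information by transitivity.
Theorem~\ref{thm:stable} is an algebraic counterpart of this passage from local to global information, valid for relations of every fixed degree and generators of every fixed rank.

\section{Computational Properties} \label{sec:alg}

In this section, $\F$ is $\Q$ or an explicitly given finite field, and time is measured in bit operations.
The numbers $\rho$ and $d$ are fixed, so $b$ and $\kappa$ are polynomial in $n$.
Over $\Q$, we take $a_k:=k-1$.
A finite field with fewer than $\kappa$ elements is replaced by an extension with between $\kappa$ and $\kappa^2$ elements, which exhaustive search finds in polynomial time.
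This is done once, for the largest matrix size that occurs.

\begin{lemma} \label{lem:search}
Given a $\rho$-generated $n\times n$ symbolic matrix and a regular point $p_1$, a closed sample can be computed in deterministic polynomial time.
Over $\Q$, we assume that $p_1$ is integral; the sample is then integral, and the maximum bit length of its coordinates exceeds that of $p_1$ by at most a polynomial in $n$.
\end{lemma}

\begin{proof}
Start with $P=(p_1)$.
This is a sample, since the constant monomial makes $\nu(p_1)$ nonzero.
In each round, enumerate the neighbors of $P$, of which there are at most $\kappa(m\kappa+1)^L$.
If some regular neighbor $p$ has $\nu(p)$ outside the current span, then append it to $P$.
Otherwise, $P$ is closed.
There are at most $b$ rounds, each consisting of linear algebra of polynomial size.

It remains to bound the numbers over $\Q$.
A Lagrange basis polynomial for the nodes $0,\ldots,r-1$ has degree less than $r$ and is integral at $r$ consecutive integers.
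It is therefore integral at every integer.
Its absolute value on $\Sigma$ is at most $\kappa^b$.
Hence, if the coordinates of $P$ are integers of absolute value at most $\beta$, then those of its neighbors are integers of absolute value at most $b\kappa^b\beta+\kappa$.
Each round thus adds $O(b\log\kappa)$ bits.
\end{proof}

We now obtain the main theorem from Theorem~\ref{thm:closed} and Lemma~\ref{lem:search}.

\begin{theorem} \label{thm:edmonds}
For every fixed $\rho$, the rank of a $\rho$-generated symbolic matrix $A$ over $\Q$ or a finite field can be computed in deterministic polynomial time.
The algorithm also finds a point $p$ with $\rank A(p)=\rank A$, in an extension field if the given field is small.
Generators of rank at most $\rho$ need not be given.
\end{theorem}

\begin{proof}
Start with $p:=0$.
Let $A(p)[I,J]$ be a largest nonsingular submatrix of $A(p)$, possibly empty.
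For each row $i\notin I$ and column $j\notin J$, let $A^{ij}:=A[I\cup\{i\},J\cup\{j\}]$, with $i$ and $j$ placed last.
By considering the Schur complement of $A[I,J]$, we see that $\rank A>|I|$ holds if and only if some $\det A^{ij}$ is a nonzero polynomial.

Let $\epsilon$ be the last unit vector of length $|I|+1$, and define
\[
\widehat{A}^{ij}:=\begin{pmatrix} A^{ij} & \epsilon\\ \epsilon^{\top} & 0\end{pmatrix}.
\]
This matrix is $\rho$-generated.
Its determinant is $-\det A[I,J]$, so $p$ is regular for it.
The last diagonal entry of its inverse is $-\det A^{ij}/\det A[I,J]$.
Using Lemma~\ref{lem:search} with $d=1$, compute a closed sample for $\widehat{A}^{ij}$ starting from $p$.
By Theorem~\ref{thm:closed}, either $\det A^{ij}$ is the zero polynomial, or it is nonzero at a point $p'$ of this sample.

If the second case occurs for some $i$ and $j$, then $\rank A(p')>\rank A(p)$; we replace $p$ by $p'$ and repeat.
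Otherwise, $\rank A(p)=\rank A$.
There are at most $\rank A$ replacements.
Over $\Q$, each of them adds only polynomially many bits to the coordinates of $p$.
\end{proof}

\begin{theorem} \label{thm:relations}
For every fixed $\rho$ and $d$, given a nonsingular $\rho$-generated symbolic matrix over $\Q$ or a finite field, a basis of the space of its relations of degree at most $d$ can be computed in deterministic polynomial time.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:edmonds} supplies a regular point, and Lemma~\ref{lem:search} supplies a closed sample.
By Theorem~\ref{thm:closed}, the relations are the solutions over the given field of a linear system of polynomial size.
\end{proof}

\begin{remark}
The constant $L(d)$ is computable from $\rho$ and $d$.
The functions $q$ and $\sigma$ are computable by construction.
For each $N$, the existence of the arrays in Lemma~\ref{lem:finite} is a first-order sentence about fields.
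The theory of algebraically closed fields is decidable, so a suitable $N$ can be found by trying $N=1,2,\ldots$.
\end{remark}

We close with three classes of instances, in all of which the given coefficient matrices already have bounded rank.

\begin{corollary} \label{cor:instances}
For all fixed $k$ and $\Delta$, the following can be computed in deterministic polynomial time:
\begin{enumerate}
\item[(i)] the rank of a symbolic matrix in which each variable occurs in at most $k$ rows, and in particular whether a determinant with at most $k$ occurrences of each variable is identically zero;
\item[(ii)] the rank of a generic partitioned matrix $(x_{\alpha\beta}A_{\alpha\beta})$, in the sense of \cite{iim,im}, whose constant blocks $A_{\alpha\beta}$ have size at most $k\times k$;
\item[(iii)] the rank of the generic $k$-dimensional rigidity matrix of a graph of maximum degree at most $\Delta$.
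\end{enumerate}
\end{corollary}

\begin{proof}
In (i) and (ii), each coefficient matrix has rank at most $k$.
In (iii), each vertex $v$ has a vector $x_v$ of $k$ variables and $k$ columns.
The row of an edge $uv$ contains $x_u-x_v$ in the columns of $u$ and $x_v-x_u$ in those of $v$, and is zero elsewhere.
Thus, each variable occurs in at most $\Delta$ rows.
Theorem~\ref{thm:edmonds} applies in all three cases.
\end{proof}

\end{document}
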